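\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={160mm,240mm},centering]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

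\title{Zero-cycles on cubic hypersurfaces over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every $p$-adic field we construct smooth cubic threefolds whose Chow group of zero-cycles of degree zero is non-zero, and we prove that this group vanishes for all smooth cubic hypersurfaces of dimension at least five.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Zero-cycles on a smooth projective variety $X$ over a $p$-adic field $k$ are usually detected by pairing them with the Brauer group. If $X$ is a hypersurface of dimension at least three, then $\Br(X)=\Br(k)$, and the pairing says nothing about the group
\[
A_0(X)=\ker\big(\deg\colon \CH_0(X)\to\Z\big).
\]
The following problem is recorded as open by Esnault and Wittenberg \cite[Example 2.10]{EW}.

\begin{question}
Does $A_0(X)$ vanish for every smooth cubic hypersurface $X$ of dimension at least three over a $p$-adic field?
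\end{question}

Vanishing is known in the case of good reduction \cite{Mad03,KS}, in dimension at least ten \cite{Mad08}, and for a diagonal threefold singled out by Colliot-Th\'el\`ene \cite[\S 12.6.2]{CT11}, see \cite{EW}. Cubic threefolds with $A_0\neq0$ are known over $\mathbb C((s))((t))$ \cite{Mad08} and over transcendental extensions of $p$-adic fields \cite{CTP,CT18}.

The answer to the question is no, but the failure is confined to small dimensions. For every finite extension $k$ of $\Q_p$, with no restriction on $p$, we prove the following.

\begin{itemize}
\item[(i)] There are smooth cubic threefolds over $k$ for which $A_0(X)$ surjects onto $\Z/3\Z$, and others for which it surjects onto $\Z/2\Z$, see Section~\ref{sec:three}. The non-zero class is a difference of two rational points, so $R$-equivalence is non-trivial as well. An example over $\Q_7$ is
\[
w_0^3+2w_1^3+4w_2^3+w_0w_1w_2=7uv(u+v).
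\]
\item[(ii)] For every prime $\ell$ there are smooth Fano hypersurfaces of degree $\ell+1$ in $\PP^{\ell^2}_k$ for which $A_0(X)$ surjects onto $\Z/\ell\Z$, see Theorem~\ref{thm:ell}. Zero-cycles invisible to the Brauer group on a rationally connected $p$-adic variety were first found by Parimala and Suresh \cite{PS}, on a quadric fibration.
\item[(iii)] Every smooth cubic hypersurface of dimension at least five over $k$ has $A_0(X)=0$. This lowers the bound of Madore \cite{Mad08} from ten to five, see Section~\ref{sec:five}.
\end{itemize}

The only dimension not covered is four, and we do not know the answer there.

The $3$-torsion in (i) is detected by a ramified Brauer class whose residues vanish at all closed points. This rests on the completely split coverings which occur in class field theory for curves over local fields \cite{Sai}. The $2$-torsion and (ii) come from a degeneration to two components whose intersection has non-trivial index. Such degenerations are used in \cite{CL,CT18} to produce zero-cycles over larger fields; the point here is to obtain an invariant over $k$ itself.

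In (iii) it is easy to see that $A_0(X)$ is killed by $3$. The main task is to show that two rational points $x,y$ have the same class, and this takes three steps.

\smallskip

{\em Step 1}: The lines through a general point of a cubic fivefold form a K3 surface, whose Euler characteristic $2$ is prime to $3$. By the methods of \cite{ELW} and \cite{Wit}, $X$ acquires a line over an extension of ramification index prime to $3$, and over an extension of residue degree prime to $3$.

\smallskip

{\em Step 2}: Norms from these extensions vanish in $A_0(X)$. If $x$ and $y$ had different classes, this would restrict the reduction of every plane cubic through them, and would force the equation of $X$ into a special shape.

\smallskip

{\em Step 3}: For an equation of this shape we write down a twisted cubic over the residue field and lift it to $X$. It joins a point equivalent to $x$ to a point equivalent to $y$.

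\smallskip

Throughout, $k$ is a finite extension of $\Q_p$, with ring of integers $\cO$, uniformizer $\pi$ and residue field $\kappa$. The valuation $\val$ is normalized by $\val(\pi)=1$. For a finite extension $L/k$ we write $e(L)$ and $f(L)$ for its ramification index and residue degree. A bar denotes reduction to the residue field.

\section{Zero-cycles and cubic forms}

\subsection{Zero-cycles}

Let $X\subset\PP^{d+1}_k$ be a smooth cubic hypersurface of dimension $d$. We denote by $T_x$ the tangent hyperplane at $x\in X(k)$, and we put $h=c_1(\cO_X(1))^d\cap[X]\in\CH_0(X)$.

\begin{lemma}\label{lem:h}
Let $\Lambda\subset\PP^{d+1}_k$ be a line. If $\Lambda\not\subset X$, then the cycle $\Lambda\cap X$ has class $h$. If $\Lambda\subset X$, then every zero-cycle of degree three on $\Lambda$ has class $h$.
\end{lemma}

\begin{proof}
In both cases the cycle represents the image of $[\Lambda]$ under the Gysin map $\CH_1(\PP^{d+1}_k)\to\CH_0(X)$, see \cite[\S 2.6]{Ful}.
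\end{proof}

\begin{proposition}\label{prop:basic}
Assume $d\geq5$.
\begin{itemize}
\item[(i)] We have $3[x]=h$ for all $x\in X(k)$, and $3A_0(X)=0$. In particular $A_0(X)\to A_0(X_L)$ is injective if $[L:k]$ is prime to $3$.
\item[(ii)] If $x,y\in X(k)$ and $y\in T_x$, then $[x]=[y]$.
\item[(iii)] If $X$ contains a line defined over $k$, then $A_0(X)=0$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Choose coordinates $(u,w)\in k\oplus k^d$ on $T_x$ with $x=(1,0)$. The equation of $X$ restricts to
\begin{equation}\label{eq:tangent}
u\,q(w)+c(w)
\end{equation}
with $q$ quadratic and $c$ cubic. As $d\geq5$, the form $q$ has a non-trivial zero $w$ over $k$. The line through $x$ and $(0,w)$ lies in $X$ or cuts out $3x$, so $3[x]=h$. For a closed point $P$ we apply this over $k(P)$ and push forward, which gives $3[P]=\deg(P)\,h$.

(ii) If $y\ne x$, the line through $x$ and $y$ gives $2[x]+[y]=h=3[x]$.

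(iii) Let $o$ be a rational point of the line. Every $T_x$ meets the line, so $[x]=[o]$ by (ii). Applying this over $k(P)$ we get $[P]=\deg(P)[o]$ for every closed point $P$.
\end{proof}

\subsection{Anisotropic cubic forms}

A form is called anisotropic if it has no non-trivial zero over its ground field. Let $G$ be an anisotropic cubic form on a finite dimensional $k$-vector space $W$. For $j\in\Z$ we set
\[
M_j=\{w\in W\mid \val G(w)\geq j\}.
\]
The next lemma goes back to Springer \cite{Spr}.

\begin{lemma}\label{lem:springer}
The $M_j$ are $\cO$-lattices with $M_{j+3}=\pi M_j$. Let $U_j\subset M_j$ be the $\cO$-span of a lift of a basis of $M_j/M_{j+1}$, and let $n_j$ be its rank. Then $n_j\leq3$ and $n_0+n_1+n_2=\dim W$. For $s\in U_j$ and $t\in U_{j+1}$ we have
\begin{equation}\label{eq:springer}
G(s+t)=\pi^jG_j(s)+\pi^{j+1}\big(R_j(s,t)+G_{j+1}(t)\big).
\end{equation}
Here $G_j$, $G_{j+1}$ and $R_j$ have coefficients in $\cO$, each monomial of $R_j$ involves both $s$ and $t$, and $\bar G_j$, $\bar G_{j+1}$ are anisotropic.
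\end{lemma}

\begin{proof}
Write $G(w+Tw')=G(w)+G'(w,w')T+G'(w',w)T^2+G(w')T^3$. If $w,w'$ are independent, this cubic has no root in $k$. It is therefore irreducible, and its Newton polygon is a segment. Hence
\begin{equation}\label{eq:newton}
3\val G'(w,w')\geq 2\val G(w)+\val G(w'),
\end{equation}
and for dependent vectors this is obvious. Thus $M_j$ is an $\cO$-module. It is open, and it is bounded because $\val G$ is bounded on the compact set of primitive vectors of any lattice. The equality $M_{j+3}=\pi M_j$ is clear and gives $n_0+n_1+n_2=\dim W$.

In a cubic monomial in $s$ and $t$, two of the three factors belong to the same summand. So each coefficient of $G(s+t)$ has one of the forms
\[
G(w),\qquad G'(w,w'),\qquad G'(w_1+w_2,w')-G'(w_1,w')-G'(w_2,w'),
\]
with $w,w',w_1,w_2$ basis vectors and $w_1,w_2$ in the same summand. Now \eqref{eq:springer} follows from \eqref{eq:newton}, since valuations are integers. If $s\in U_j$ is primitive, then $s\notin M_{j+1}$, so $G_j(s)$ is a unit. Finally $n_j\leq 3$ by the Chevalley--Warning theorem.
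\end{proof}

\begin{lemma}\label{lem:finite}
Let $g$ be an anisotropic cubic form in $n$ variables over $\kappa$.
\begin{itemize}
\item[(i)] If $n=3$, then $g$ is geometrically a product of three independent linear forms, whose zero lines are Galois conjugate.
\item[(ii)] If $n=2$, then for each $c\in\kappa^\times$ there is $s\in\kappa^2$ with $g(s)=c$ and $dg(s)\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Any other plane cubic is smooth, contains a rational line, or has a unique singular point. In each case it has a $\kappa$-point.

(ii) If $p\neq3$, the plane cubic $g(s)=cz^3$ is smooth and so has a $\kappa$-point. At this point $z\neq0$, and $dg(s)\neq0$ by Euler's formula. Let $p=3$, and let $a,b$ be the coefficients of $s_1^2s_2$ and $s_1s_2^2$ in $g$. They are not both zero, since $g$ is not a cube. As $dg=(bs_2-as_1)(s_2\,ds_1-s_1\,ds_2)$, there is $s$ with $dg(s)\neq0$. Every element of $\kappa$ is a cube, so we can rescale $s$ to get $g(s)=c$.
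\end{proof}

\begin{proposition}\label{prop:collinear}
If $\dim W\geq6$, then for every cubic field extension $L/k$ there is a line in $\PP(W)$ whose intersection with $\{G=0\}$ is isomorphic to $\Spec L$.
\end{proposition}

\begin{proof}
At least two of $n_0,n_1,n_2$ are $\geq2$. After multiplying $G$ by a power of $\pi$ we may assume $n_0,n_1\geq2$. If $L$ is unramified, the line spanned by two basis vectors of $U_0$ works.

Otherwise $L$ is defined by an Eisenstein form
$\xi^3+\pi a_1\xi^2\eta+\pi a_2\xi\eta^2+\pi a_3\eta^3$, with $a_i\in\cO$ and $a_3$ a unit. For unknowns $s_0,s_1\in U_0$ and $t_0,t_1\in U_1$, formula \eqref{eq:springer} gives
\[
G\big(\xi(s_0+t_1)+\eta(t_0+\pi s_1)\big)=c_0\xi^3+\pi c_1\xi^2\eta+\pi c_2\xi\eta^2+\pi c_3\eta^3 ,
\]
where the $c_i$ are polynomials over $\cO$ in the unknowns. Modulo $\pi$ we have
\begin{align*}
c_0&\equiv G_0(s_0), & c_2&\equiv dG_1(t_0)\,t_1+(\text{terms in } s_0,t_0),\\
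c_3&\equiv G_1(t_0), & c_1&\equiv dG_0(s_0)\,s_1+(\text{terms in } s_0,t_0,t_1).
\end{align*}
We solve $(c_0,c_1,c_2,c_3)=(1,a_1,a_2,a_3)$ modulo $\pi$ by choosing $s_0,t_0$ according to Lemma~\ref{lem:finite}(ii), then $t_1$, and then $s_1$. The Jacobian matrix at this solution is block triangular of rank four, so Hensel's lemma gives a solution over $\cO$. The vectors $s_0+t_1$ and $t_0+\pi s_1$ are independent because the Eisenstein form is irreducible, and they span the required line.
\end{proof}

\section{Zero-cycles on cubic threefolds}\label{sec:three}

For a prime $\ell$, by a \emph{norm lift} of degree $\ell$ we mean a form of degree $\ell$ in $\ell$ variables over $\cO$ which reduces to the norm form of the extension of $\kappa$ of degree $\ell$. This norm form remains anisotropic over extensions of $\kappa$ of degree prime to $\ell$. Hence, if $N$ is a norm lift and $\nu$ is a valuation whose ring dominates $\cO$, with residue field of degree prime to $\ell$ over $\kappa$, then
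\begin{equation}\label{eq:norm}
\nu(N(w))=\ell\cdot\min_i\nu(w_i).
\end{equation}

\subsection{The $3$-primary part}

Let $g$ be a norm lift of degree three which defines a smooth plane curve over $k$. Such forms exist, since norm lifts are Zariski dense among ternary cubic forms. Then
\begin{equation}\label{eq:example}
X\colon\quad g(w_0,w_1,w_2)=\pi\,uv(u+v)
\end{equation}
is a smooth cubic threefold. It contains the points $x=\{w=0,\ v=0\}$ and $y=\{w=0,\ u=0\}$. Put $r=u/v$. For a closed point $P\in X$ we define $\alpha(P)\in\Z/3\Z$ by
\[
\alpha(P)=\begin{cases}
\val\big(N_{k(P)/k}\,r(P)\big) & \text{if } uv\neq0 \text{ at } P,\\
1 & \text{if } P=x,\\
-1 & \text{if } P=y,\\
0 & \text{otherwise.}
\end{cases}
\]

\begin{theorem}\label{thm:three}
The function $\alpha$ induces a homomorphism $\CH_0(X)\to\Z/3\Z$, which is non-zero on $[x]-[y]$.
\end{theorem}

\begin{proof}
Let $j\colon C\to X$ be the normalization of an integral curve in $X$, and let $\varphi\in k(C)^\times$. For a closed point $Q\in C$ write $\alpha(Q)=\alpha(j_*Q)$ and $f(Q)=f(k(Q))$. We have to prove
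\begin{equation}\label{eq:sum}
\sum_Q\ord_Q(\varphi)\,\alpha(Q)=0.
\end{equation}
Two observations will be used. If $3\mid f(Q)$, then $[k(Q):k]$ and the valuations of all norms from $k(Q)$ are divisible by $3$, so $\alpha(Q)=0$. If $3\nmid f(Q)$, then $g$ is anisotropic over $k(Q)$ by \eqref{eq:norm}.

Suppose that $uv$ vanishes on $C$. The $w_i$ do not all vanish on $C$, so they define a morphism from $C$ to the plane curve $g=0$. Hence $3\mid f(Q)$ for all $Q$, and \eqref{eq:sum} holds.

Otherwise $r\in k(C)^\times$, and we consider the tame symbols
\[
\partial_Q=(-1)^{\ord_Q(r)\ord_Q(\varphi)}\big(r^{\ord_Q\varphi}/\varphi^{\ord_Qr}\big)(Q)\in k(Q)^\times .
\]
Weil reciprocity says that $\prod_QN_{k(Q)/k}\,\partial_Q=1$. So it suffices to show
\begin{equation}\label{eq:local}
\val\big(N_{k(Q)/k}\,\partial_Q\big)\equiv\ord_Q(\varphi)\,\alpha(Q)\pmod 3
\end{equation}
for all $Q$. This is clear if $uv\neq0$ at $j(Q)$, or if $3\mid f(Q)$. In the remaining case $g$ is anisotropic over $k(Q)$ and $g(w)$ vanishes at $Q$, so $j(Q)$ is $x$ or $y$.

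Assume $j(Q)=x$ and work in the chart $u=1$, where $r=\pi(1+v)/g(w)$. Let $\tau$ be a local parameter at $Q$ and write $w=\tau^nw'$, with $w'$ regular and non-zero at $Q$. Then $r=\tau^{-3n}r'$, where $r'$ is a unit at $Q$ with $r'(Q)=\pi/g(w'(Q))$. Modulo cubes, $\partial_Q$ equals $r'(Q)^{\ord_Q\varphi}$. By \eqref{eq:norm} the normalized valuation of $g(w'(Q))$ in $k(Q)$ is divisible by $3$. So the left side of \eqref{eq:local} is congruent to $\ord_Q(\varphi)\,[k(Q):k]$, as required. If $j(Q)=y$, then $r=g(w)/(\pi(1+u))$ in the chart $v=1$, and the same computation gives the opposite sign.

Finally $\alpha(x)-\alpha(y)=2\neq0$.
\end{proof}

\begin{remark}
Up to normalization, $\alpha$ is evaluation of the cyclic algebra $(\chi,u/v)$, where $\chi$ is an unramified cubic character of $k$. Algebras of this kind are classical on cubic surfaces \cite{Man}. On $X$ the algebra ramifies along two cones over the curve $g=0$. The covering of this curve defined by $\chi$ splits at every closed point, so it is annihilated by the image of the reciprocity map \cite{Sai}. In the language of Kato and Kuzumaki \cite{KK}, the norm group of the curve is a proper subgroup of $k^\times$.
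\end{remark}

\subsection{The $2$-primary part}

We treat an arbitrary prime $\ell$; cubic threefolds are the case $\ell=2$. Let $N$ be a norm lift of degree $\ell$ and put
\[
\Phi(w)=\sum_{i=0}^{\ell-1}\pi^iN(w^{(i)}),
\]
where $w=(w^{(0)},\dots,w^{(\ell-1)})$ consists of $\ell$ blocks of $\ell$ variables. Let $X\subset\PP^{\ell^2}_k$ be a smooth hypersurface of degree $\ell+1$ whose equation $F\in\cO[t,w]$ satisfies
\begin{equation}\label{eq:reducible}
F\equiv t\,\big(\Phi(w)-t^\ell\big)\pmod{\pi^{2\ell}}.
\end{equation}
Again such $F$ exist by Zariski density. For a closed point $P\in X$, represented by a primitive vector over the ring of integers of $k(P)$, we set $\varepsilon(P)=1$ if $\val t(P)<\ell$, and $\varepsilon(P)=0$ otherwise.

\begin{theorem}\label{thm:ell}
The function $P\mapsto\varepsilon(P)\deg(P)$ induces a homomorphism $\CH_0(X)\to\Z/\ell\Z$, which is non-zero on a difference of two rational points.
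\end{theorem}

\begin{proof}
Let $C\to X$ be the normalization of an integral curve in $X$. By resolution of singularities of arithmetic surfaces \cite{Lip}, there is a regular proper flat model $\cC$ of $C$ over $\cO$ with the following properties: the reduced special fibre has simple normal crossings, the map to $X$ extends to $\cC\to\PP^{\ell^2}_\cO$, and the ideal sheaf $(t,\pi^\ell)$ is invertible on $\cC$. We regard the homogeneous coordinates as functions by means of local trivializations of the hyperplane bundle.

Write the special fibre as $\cC_s=\sum m_EE$, and put $\val_E=\ord_E/m_E$. Set $\varepsilon(E)=1$ if $\val_E(t)<\ell$, and $\varepsilon(E)=0$ otherwise. For a horizontal prime divisor of $\cC$ we define $\varepsilon$ through the image of its generic point in $X$. Call a closed point $z\in\cC$ \emph{critical} if it lies on a component $E$ with $\val_E(t)=\ell$.

If $z$ is not critical, then $\varepsilon$ takes the same value on all prime divisors through $z$. Indeed, either $\pi^\ell$ divides $t$ at $z$ and the value is $0$, or $\pi^\ell/t$ lies in the maximal ideal and the value is $1$.

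\begin{claim}
If $z$ is critical and $[\kappa(z):\kappa]$ is prime to $\ell$, then every component of $\cC_s$ through $z$ has multiplicity divisible by $\ell$.
\end{claim}

To see this, let $E\ni z$ satisfy $\val_E(t)=\ell$. Choose regular parameters $\tau,\tau'$ at $z$ such that $\tau$ defines $E$ and $\pi$ is a unit times $\tau^m\tau'^{\,m'}$, with $m'\geq0$. Let $\nu\colon k(C)^\times\to\Z^2$ be the rank two valuation attached to $z\in E$, with $\nu(\tau)=(1,0)$ and $\nu(\tau')=(0,1)$. Its residue field is $\kappa(z)$. From \eqref{eq:reducible} we get $\val_E\Phi(w)\geq\ell$. On the other hand $t$ vanishes at $z$, so some block $w^{(i)}$ does not, and then $\nu(\pi^iN(w^{(i)}))=i\,\nu(\pi)<\nu(\Phi(w))$. The minimum of $\nu$ on the summands of $\Phi(w)$ is therefore attained for two indices $j\neq j'$. By \eqref{eq:norm} we have $(j-j')\,\nu(\pi)\in\ell\Z^2$. Thus $\ell$ divides $m$ and $m'$, which proves the claim.

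Now put $V=\sum\varepsilon(E)m_EE$. We assert that for each prime divisor $Z$ of $\cC$ the intersection numbers over $\kappa$ satisfy
\begin{equation}\label{eq:intersection}
(V\cdot Z)\equiv\varepsilon(Z)\,(\cC_s\cdot Z)\pmod\ell .
\end{equation}
The divisor $V-\varepsilon(Z)\cC_s$ is, up to sign, the sum of the $m_EE$ with $\varepsilon(E)\neq\varepsilon(Z)$. It meets $Z$ properly and only in critical points, and by the claim each of these contributes a multiple of $\ell$. This proves \eqref{eq:intersection}. The number $(\cC_s\cdot Z)$ is zero if $Z$ is vertical, and it is $\deg(Q)$ if $Z$ is the closure of $Q\in C$. For $\varphi\in k(C)^\times$ we obtain
\[
0=(V\cdot\dv_\cC\varphi)\equiv\sum_Q\ord_Q(\varphi)\,\varepsilon(Q)\deg(Q)\pmod\ell ,
\]
so the homomorphism is well defined.

Choose $w$ over $\cO$ with $N(w^{(0)})\equiv1$ modulo $\pi$. Then $(1,\bar w)$ is a smooth point of $\bar F=0$, and it lifts to a rational point with $\varepsilon=1$. Moreover $F(0,w)\in\pi^{2\ell}\cO$, and $\partial F/\partial t$ is a unit at $(0,w)$. Hensel's lemma gives a rational point $(t,w)$ with $\val(t)\geq2\ell$, and there $\varepsilon=0$.
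\end{proof}

Rational points which are $R$-equivalent have the same class in $\CH_0$. Taking the two constructions together, we get:

\begin{corollary}
Let $\ell\in\{2,3\}$. Over every $p$-adic field there is a smooth cubic threefold $X$ such that $A_0(X)/\ell\neq0$ and $R$-equivalence on $X$ is non-trivial.
\end{corollary}

\begin{remark}
The norm form of $\mathbb F_7(\sqrt[3]{2})$ is $w_0^3+2w_1^3+4w_2^3+w_0w_1w_2$, and the same polynomial defines a smooth curve over $\Q$. This gives the example of the introduction. In general $g$ and $\pi$ can be chosen over any number field which is dense in $k$. So over every number field, including the totally imaginary ones, there is a smooth cubic threefold with two rational points that are not rationally equivalent.
\end{remark}

\section{Zero-cycles on cubic hypersurfaces of dimension at least five}\label{sec:five}

In this section $X\subset\PP^{d+1}_k$ is a smooth cubic hypersurface of dimension $d\geq5$, with equation $F$.

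\subsection{Lines}

We use the theorem of Cossart and Piltant \cite[Theorem 1.1]{CP}: a reduced separated noetherian quasi-excellent scheme of dimension at most three admits a proper birational morphism from a regular scheme, which is an isomorphism over the regular locus. The two Euler characteristic arguments in the next proof are those of \cite{ELW} and \cite{Wit}.

\begin{proposition}\label{prop:lines}
Assume $X(k)\neq\emptyset$. There are finite extensions $L_1$ and $L_2$ of $k$, with $e(L_1)$ and $f(L_2)$ prime to $3$, over each of which $X$ contains a line.
\end{proposition}

\begin{proof}
Passing to a smooth linear section through a rational point, we may assume $d=5$. The scheme of lines on $X$ is smooth of dimension six \cite{AK}, so the universal line is smooth of dimension seven. Its fibre over $x\in X(k)$ is the subscheme $Z\subset\PP^4_k$ given by $q=c=0$, in the notation of \eqref{eq:tangent}. The set $X(k)$ is Zariski dense by the implicit function theorem. By generic smoothness we can therefore choose $x$ such that $Z$ is a smooth surface. It is then a K3 surface, and $\chi(Z,\cO_Z)=2$.

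Resolving the closure of $Z$ in $\PP^4_\cO$, we obtain a regular proper flat model $\cZ$. Its special fibre $\cZ_s$ has Euler characteristic $2$ over $\kappa$.

Suppose that all components of $\cZ_s$ have multiplicity divisible by $3$, say $\cZ_s=3D$. The function $j\mapsto\chi(\cO_D(-jD))$ is polynomial and periodic, hence constant. This gives
\[
2=\sum_{j=0}^2\chi(\cO_D(-jD))=3\chi(\cO_D),
\]
which is absurd. So some component has multiplicity $m$ prime to $3$. A regular curve in $\cZ$ transversal to this component at a general closed point yields a point of $Z$ over a field $L_1$ with $e(L_1)=m$.

Suppose next that all closed points of $\cZ_s$ have degree divisible by $3$. Let $Y$ be the normalization of an integral closed subscheme of $\cZ_s$, and let $\kappa'=H^0(Y,\cO_Y)$. Then $Y$ is geometrically integral over $\kappa'$, so by the Lang--Weil estimates it has a closed point of degree prime to $3$ over $\kappa'$. Hence $3$ divides $[\kappa':\kappa]$, and therefore also the Euler characteristic of $\cO_Y$ over $\kappa$. The direct images of the sheaves $\cO_Y$ generate the Grothendieck group of coherent sheaves on $\cZ_s$. We reach the same contradiction.

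So there is a closed point $z\in\cZ_s$ of degree prime to $3$. A regular local ring of dimension at least two has infinitely many pairwise non-associate regular parameters, for instance $\tau_1-\tau_2^n$, and only finitely many of them divide a given non-zero element. Using this twice, we find a quotient of $\cO_{\cZ,z}$ which is a discrete valuation ring in which $\pi\neq0$. It defines a horizontal curve, and thus a point of $Z$ over a field $L_2$ with residue field $\kappa(z)$.
\end{proof}

\subsection{Plane cubics}

For an elliptic curve $J$ over $k$, let $J^0(k)$ be the group of points which specialize to the identity component of the N\'eron model. If $L/k$ is finite and unramified, the norm $J^0(L)\to J^0(k)$ is surjective. This is a standard consequence of Lang's theorem, see \cite[\S 4]{Maz}.

\begin{proposition}\label{prop:plane}
Let $\Gamma\subset X$ be a smooth plane cubic and let $x,y\in\Gamma(k)$. Then $[x]=[y]$ in $\CH_0(X)$ in each of the following cases:
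\begin{itemize}
\item[(i)] $x$ and $y$ extend to sections of a smooth $\cO$-scheme whose generic fibre is open in $\Gamma$ and whose special fibre is connected;
\item[(ii)] the Jacobian $J$ of $\Gamma$ has split multiplicative reduction.
\end{itemize}
\end{proposition}

\begin{proof}
Let $K$ be the kernel of $J(k)=A_0(\Gamma)\to A_0(X)$, and let $L_1,L_2$ be as in Proposition~\ref{prop:lines}. By Proposition~\ref{prop:basic}, $K$ contains $3J(k)$ and the norms from $J(L_1)$ and $J(L_2)$. Let $L_0$ be the maximal unramified subextension of $L_1/k$. As $[L_1:L_0]$ is prime to $3$, the group $K$ contains the norms from $J(L_0)$. So it contains $J^0(k)$.

In case (i) the map $P\mapsto P-x$ extends to a morphism from the given smooth scheme to the N\'eron model. It sends the connected special fibre to the identity component, so $y-x\in J^0(k)$.

In case (ii) we have $J(L)=L^\times/q^{\Z}$ for all finite $L/k$, compatibly with norms, and $J^0(k)$ is the image of $\cO^\times$. The norm of a uniformizer of $L_2$ has valuation $f(L_2)$, which is prime to $3$. Together with units and cubes it generates $k^\times$, so $K=J(k)$.
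\end{proof}

\subsection{Twisted cubics}

Let $g_1(s)$ and $g_2(t)$ be anisotropic cubic forms on two non-zero $\kappa$-vector spaces, at least one of which has dimension three. Let $a(s,t)$ and $b(s,t)$ be bilinear forms, and set
\begin{equation}\label{eq:H}
H(u,v,s,t)=uv(u+v)+u\,a(s,t)+v\,b(s,t)+g_1(s)+g_2(t).
\end{equation}

\begin{lemma}\label{lem:twisted}
Over some finite extension of $\kappa$ of degree prime to $3$ there is a vector of polynomials
\[
\gamma(S)=(\lambda S^3,\ \mu,\ \alpha S,\ \beta S^2),\qquad\lambda\mu\neq0,
\]
such that $H(\gamma)=0$ and such that every polynomial of degree $\leq9$ in $S$ is of the form $dH(\gamma)\,\delta$, for a vector $\delta$ of polynomials of degree $\leq3$.
\end{lemma}

\begin{proof}
The statement is symmetric under $(u,v,s,t)\mapsto(v,u,t,s)$ and $S\mapsto1/S$, so we may assume that $g_1$ has three variables. Fix a $\kappa$-rational vector $\beta\neq0$. Below, $a$ and $b$ stand for the linear forms $a(\alpha,\beta)$ and $b(\alpha,\beta)$ in $\alpha$. Choose a non-zero common zero $\sigma$ of these two forms, and put $Q(\alpha)=dg_1(\alpha)\,\sigma$. By Lemma~\ref{lem:finite}(i), the quadratic form $Q$ is not zero.

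Consider the cubic surface with homogeneous coordinates $(\alpha,z)$ given by
\begin{equation}\label{eq:surface}
z(z+a)(z+b)-g_1(\alpha)g_2(\beta)=0.
\end{equation}
It is geometrically integral. Otherwise the left side has a linear factor $z-r_1(\alpha)$, where $r_1$ divides $g_1$. Taking conjugates, we see from Lemma~\ref{lem:finite}(i) that it equals $(z-r_1)(z-r_2)(z-r_3)$ with $r_1,r_2,r_3$ independent. Then $r_1r_2+r_1r_3+r_2r_3=ab$. This is impossible, because the quadratic form on the left is irreducible.

By the Lang--Weil estimates, the surface \eqref{eq:surface} has a point with $Q(\alpha)g_1(\alpha)\neq0$ over an extension of degree prime to $3$. Put
\[
\lambda=-\frac{g_2(\beta)}{z+a},\qquad \mu=-\frac{g_1(\alpha)}{z+b}.
\]
Then $\lambda\mu=z\neq0$, and
\[
H(\gamma)=\big(\mu(\lambda\mu+b)+g_1(\alpha)\big)S^3+\big(\lambda(\lambda\mu+a)+g_2(\beta)\big)S^6=0 .
\]
The derivatives of $H$ at $\gamma$ in the directions $\sigma$, $u$ and $v$ are
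\[
Q(\alpha)S^2,\qquad \mu^2+(2\lambda\mu+a)S^3,\qquad \lambda^2S^6+(2\lambda\mu+b)S^3 .
\]
Multiply them by polynomials of degree $\leq3$. The first gives $S^2,\dots,S^5$, the second then gives $1$ and $S$, and the third gives $S^6,\dots,S^9$ in turn.
\end{proof}

\subsection{Rational points}

\begin{theorem}\label{thm:points}
Any two points of $X(k)$ have the same class in $\CH_0(X)$.
\end{theorem}

The proof occupies this subsection. Suppose that $x,y\in X(k)$ satisfy $[x]\neq[y]$. By Proposition~\ref{prop:basic}(i) this persists over extensions of degree prime to $3$, so everything we deduce holds over such extensions too.

By Proposition~\ref{prop:basic}, $X$ contains no line over $k$, and we have $y\notin T_x$ and $x\notin T_y$. So the line through $x$ and $y$ meets $X$ in a third point $z\neq x,y$. From $[x]+[y]+[z]=h=3[x]=3[y]$ we see that the three classes are pairwise distinct. The space $T_x\cap T_y=\PP(W)$ is disjoint from the line, and $\dim W=d$. After rescaling, we have coordinates $(u,v,w)\in k^2\oplus W$ with $x=(1,0,0)$, $y=(0,1,0)$ and
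\begin{equation}\label{eq:F}
F=uv\big(u+v+m(w)\big)+u\,q_1(w)+v\,q_2(w)+G(w),
\end{equation}
where $m$ is linear, $q_1,q_2$ are quadratic and $G$ is cubic. Each $w\in W\setminus\{0\}$ gives a plane section through $x,y,z$, namely
\begin{equation}\label{eq:Gamma}
\Gamma_w\colon\quad uv\big(u+v+m(w)r\big)+\big(u\,q_1(w)+v\,q_2(w)\big)r^2+G(w)r^3=0 .
\end{equation}

\begin{claim}\label{claim:shape}
For every $w\neq0$ the curve $\Gamma_w$ is smooth. Moreover $G(w)\neq0$, and
\[
3\nmid\val G(w),\qquad \val m(w)>\tfrac13\val G(w),\qquad \val q_i(w)>\tfrac23\val G(w).
\]
\end{claim}

\begin{proof}
The line $r=0$ meets $\Gamma_w$ transversally in $x,y,z$. If $\Gamma_w$ were geometrically reducible, it would contain a line. That line would be the only component through one of these points, so it would be defined over $k$. If $\Gamma_w$ were geometrically integral and singular, its normalization would be a $\PP^1_k$ joining $x$ and $y$. Both are excluded, so $\Gamma_w$ is smooth. In particular
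\[
\rho=\min\big\{\val m(w),\ \tfrac12\val q_1(w),\ \tfrac12\val q_2(w),\ \tfrac13\val G(w)\big\}
\]
is finite. The remaining assertions follow once we know that $2\rho\notin\Z$.

Suppose $2\rho\in\Z$. After a ramified quadratic extension of $k$ and a rescaling of $w$ we have $\rho=0$. Then \eqref{eq:Gamma} defines a flat model over $\cO$, whose special fibre meets $r=0$ transversally in $\bar x,\bar y,\bar z$. Assume that two of these lie on the same geometric component. Deleting the other components and the singular points of the special fibre, we get a smooth $\cO$-scheme as in Proposition~\ref{prop:plane}(i). This contradicts the fact that the three classes are distinct.

So the special fibre consists of three lines. Those through $\bar x$ and $\bar y$ are the tangent lines $v=0$ and $u=0$. Thus $q_1(w)$, $q_2(w)$ and $G(w)$ reduce to zero, and $m(w)$ is a unit. The special fibre is then a triangle of rational lines, and $\Gamma_w$ has split multiplicative reduction. This contradicts Proposition~\ref{prop:plane}(ii).
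\end{proof}

We apply Lemma~\ref{lem:springer} to $G$. By the claim $n_0=0$. Since $n_1+n_2=d\geq5$, both $n_1$ and $n_2$ are non-zero and one of them equals $3$. Furthermore $M_1=U_1\oplus U_2$. The claim also shows that $m,q_1,q_2$ take values in $\pi\cO$ on $M_1$, and that $q_1,q_2$ take values in $\pi^2\cO$ on $U_2$. For linear and quadratic forms, the same bounds then hold for the coefficients.

\begin{claim}\label{claim:near}
If $P=(1,v_0,w)\in X(k)$ with $v_0\in\pi\cO$ and $w\in M_1$, then $[P]=[x]$. If $P=(u_0,1,w)\in X(k)$ with $u_0\in\pi\cO$ and $w\in M_1$, then $[P]=[y]$.
\end{claim}

\begin{proof}
By symmetry we only treat the first case. If $w=0$, then $P=x$. Otherwise write $m,q_1,q_2,G\in\pi\cO$ for the values at $w$, and let $c\neq0$ be an element of smallest valuation among $q_1$ and $G$. Putting $u=1$ and $v=cv'$ in \eqref{eq:Gamma}, we obtain an affine curve over $\cO$:
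\[
v'\,(1+cv'+mr+q_2r^2)+(q_1/c)\,r^2+(G/c)\,r^3=0 .
\]
Its generic fibre is open in $\Gamma_w$ and its special fibre is an affine line, so it is smooth over $\cO$. The point $x$ is the section $(v',r)=(0,0)$. The point $P$ is $(v_0/c,1)$, which is integral because $v_0(1+v_0+m+q_2)=-(q_1+G)$. Now Proposition~\ref{prop:plane}(i) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
Let $\cO'=\cO[\varpi]$ with $\varpi^3=\pi$. With variables $s$ on $U_1$ and $t$ on $U_2$, define
\[
F'(u,v,s,t)=F(u,\ v,\ \varpi^{-1}s+\varpi^{-2}t).
\]
By \eqref{eq:springer} and the bounds preceding Claim~\ref{claim:near}, $F'$ has coefficients in $\cO'$. Modulo $\varpi$ the contributions of $m$, of $R_1$, and of the restrictions of $q_1,q_2$ to $U_1$ and to $U_2$ disappear. So the reduction of $F'$ is a form $H$ as in \eqref{eq:H}, with $g_i=\bar G_i$. After an unramified extension of $k$ of degree prime to $3$, we may assume that the vector $\gamma$ of Lemma~\ref{lem:twisted} is defined over $\kappa$.

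We lift $\gamma$ in such a way that the resulting curve is defined over $k$. Give $\cO'[S]$ the $\Z/3\Z$-grading in which $\cO$ has weight $0$, while $\varpi$ and $S$ have weight $1$. This induces a grading of $\kappa[S]$. A vector $(u,v,s,t)$ of polynomials of degree $\leq3$ in $S$ will be said to have \emph{type} $e$ if its entries are homogeneous of weights $e,e,e+1,e+2$. Then $\gamma$ has type $0$, the form $F'$ sends vectors of type $0$ to elements of weight $0$, and $dH(\gamma)$ sends vectors of type $e$ to elements of weight $e$.

Let $\gamma_1$ be a lift of $\gamma$ of type $0$. Suppose we have a lift $\gamma_n$ of type $0$ with $F'(\gamma_n)=\varpi^n\theta$, where $n\geq1$ and $\theta\in\cO'[S]$. Then $\theta$ has degree $\leq9$ and weight $-n$. By Lemma~\ref{lem:twisted} there is $\bar\delta$ with $dH(\gamma)\,\bar\delta=-\bar\theta$, and we may replace $\bar\delta$ by its component of type $-n$. Lift it to a vector $\delta$ of type $-n$. Then $\gamma_{n+1}=\gamma_n+\varpi^n\delta$ has type $0$, and $\varpi^{n+1}$ divides $F'(\gamma_{n+1})$. The $\gamma_n$ converge to a lift $(u,v,s,t)$ of $\gamma$, of type $0$, on which $F'$ vanishes.

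The entries of $(u,v,\varpi^{-1}s+\varpi^{-2}t)$ have weight $0$, so they are polynomials over $k$ in the variable $S/\varpi$. They define a morphism $\PP^1_k\to X$, whose values at $0$ and $\infty$ are given by the coefficients of $S^0$ and $S^3$. For reasons of weight, these coefficients of $s$ lie in $\varpi U_1$ and those of $t$ lie in $\varpi^2U_2$. So both points have their $W$-component in $M_1$. Their coordinates $(u,v)$ lie in $\cO^2$ and reduce to $(0,\mu)$ and $(\lambda,0)$ respectively. By Claim~\ref{claim:near}, the two points have classes $[y]$ and $[x]$. Hence $[x]=[y]$, a contradiction.
\end{proof}

\subsection{The vanishing theorem}

It remains to pass from rational points to closed points. This needs an argument because $X(k)$ may be empty.

\begin{theorem}\label{thm:vanishing}
Let $X$ be a smooth cubic hypersurface of dimension at least five over a $p$-adic field $k$. Then $A_0(X)=0$.
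\end{theorem}

\begin{proof}
Let $\zeta$ be a zero-cycle of degree zero. Choose a finite Galois extension of $k$ containing the residue fields of the points in its support. By Proposition~\ref{prop:basic}(i) we may replace $k$ by the fixed field of a $3$-Sylow subgroup. For each point $P$ in the support of $\zeta$ there is then a tower
\[
k=k_0\subset k_1\subset\dots\subset k_n=k(P)
\]
of cubic extensions. Let $i$ be minimal with $X(k_i)\neq\emptyset$, and let $x\in X(k_i)$ be any point. Theorem~\ref{thm:points}, applied over $k(P)$, gives
\[
[P]=[k_n:k_i]\cdot N_{k_i/k}[x].
\]
If $X(k)\neq\emptyset$, then $i=0$ and we can use the same $x$ for all $P$. So $[\zeta]=\deg(\zeta)[x]=0$.

Otherwise $i\geq1$, and $F$ is an anisotropic form in at least seven variables over $k_{i-1}$. By Proposition~\ref{prop:collinear} we can choose $x$ so that $N_{k_i/k_{i-1}}[x]$ is the class of a line section. It follows that $[P]=\frac13\deg(P)\,h$ for every $P$ in the support of $\zeta$, and again $[\zeta]=0$.
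\end{proof}

\end{document}
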